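\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}_N}
\newcommand{\bP}{\mathbf{P}_N}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\vp}{\varphi}
\newcommand{\hp}{\hat\varphi}
\newcommand{\bk}{\bar\kappa}

\title[Hydrodynamics of the zero-range process on weighted graphs]{Hydrodynamics of the zero-range process on weighted graphs, with or without condensation}
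\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the zero-range process on a large weighted graph follows the nonlinear heat equation of that graph. For jump rates with a finite positive limit, the initial configuration may be any configuration of bounded mean density. The only condition on the graph is that a random walk is unlikely to be at its starting point after a macroscopic time. This condition is also necessary, and it holds on all growing connected graphs with unit conductances, at every diverging time scale. Unbounded rates are treated as well. We use neither attractiveness nor a spectral gap for the particle system.

The rates covered include the standard condensing ones, whose hydrodynamic limit above the critical density was, to our knowledge, open even on the torus. We obtain this limit on the torus and on the Sierpinski gasket. In dimension $d\ge3$ we show that sparse condensates lead to a different equation, which contains a capacity term.
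\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A vapor can hold only so much matter. Past the saturation density, the excess collects in droplets which carry a positive fraction of the mass in a negligible fraction of the volume. This is awkward for a microscopic derivation of hydrodynamics. The usual argument divides space into small regions and describes each one by the equilibrium state of the same density. If most of the mass in a region sits in a few droplets, its density may say nothing about the surrounding vapor.

The zero-range process \cite{Spitzer} is the simplest particle system in which this happens. Particles leave a vertex at a rate $g(k)$ which depends only on the number $k$ of particles there. If $g$ decreases slowly enough to a positive limit, there is a critical density $\rho_c$ above which the excess mass condenses \cite{Evans,GSS}. The density is expected to solve $\partial_t\rho=\Delta\Phi(\rho)$, with $\Phi$ constant on $[\rho_c,\infty)$. The classical theorems on the torus \cite[Chapters 5--6]{KL} exclude condensation. Stamatakis \cite{Stam} treated smooth profiles which stay below $\rho_c$. For general profiles, Loulakis and Stamatakis \cite{LS} obtained measure-valued solutions, and a closed equation conditionally on a two-blocks estimate.

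A second difficulty appears when the lattice is replaced by a network without symmetries. Chen \cite{Chen} proved local ergodicity for the exclusion process on strongly recurrent weighted graphs, using his moving particle lemma \cite{ChenMPL}. He asked whether strong recurrence can be removed, and whether there is a two-blocks estimate for the zero-range process on a weighted graph. For non-condensing rates, hydrodynamic limits are known on particular graphs, such as the Sierpinski gasket \cite{Jara}, lattices with random conductances \cite{GJ}, and percolation clusters \cite{Fag}.

The goal of this paper is to resolve both difficulties for the zero-range process. We compare the process with the solution of $\partial_t\rho=\Delta\Phi(\rho)$ \emph{on the same graph}. No limiting space is needed for this comparison, and the graph equation keeps track of how quickly each condensate can exchange mass with its surroundings. The passage to the continuum is then a deterministic problem.

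The proof builds on the $H_{-1}$ method of Chang and Yau \cite{CY}, which was applied to zero-range processes by Gravner and Quastel \cite{GQ} and by Jara \cite{Jara}. We add three ingredients.
\begin{itemize}
\item An approximate version of the Georgii--Nguyen--Zessin equation \cite{NZ}, valid on any graph, replaces the one-block and two-blocks estimates. It rests on a representation of the Dirichlet form which Hermon and Salez \cite{HS} used for spectral gaps.
\item An identity for the resolvent controls the It\^o correction, so that no Green's function estimates are needed.
\item The $H_{-1}$ distance is modified by the value of an obstacle problem. This controls condensates on sets which are too sparse for entropy to detect.
\end{itemize}

\section{Setup and main results}\label{sec:main}

For a finite set $V$ with $n$ elements and $u,v:V\to\mathbb R$, we write $\av{u}=n^{-1}\sum_x u(x)$ and $\av{u,v}=\av{uv}$. The indicator of a vertex $x$ is $\delta_x$, and $\mu[F]$ is the integral of $F$ against $\mu$. The value of the constant $C$ may vary, but it never depends on the graph.

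\subsection{Random walk on a weighted graph}

A weighted graph is a finite set $V$ with conductances $c_{xy}=c_{yx}\ge0$. \emph{The time scale is included in the conductances.} Thus $c_{xy}=N^2$ for neighbors in the discrete torus of side $N$ under diffusive scaling. Set
\[
\Delta u(x)=\sum_y c_{xy}[u(y)-u(x)],\qquad
\cE(u,v)=\av{u,-\Delta v}=\frac1{2n}\sum_{x,y}c_{xy}[u(x)-u(y)][v(x)-v(y)],
\]
and $\cE(u)=\cE(u,u)$. The resolvents $P_\epsilon=(1-\epsilon\Delta)^{-1}$ and $G=P_1$ are symmetric stochastic matrices. Put
\[
\kappa(x)=G(x,x),\qquad \bk=\av{\kappa}.
\]
So $\bk$ is the probability that the walk generated by $\Delta$, started uniformly, is at its starting point at an independent exponential time of mean one.

We use the dual norms $\|u\|_+^2=\av{u^2}+\cE(u)$ and $\|\zeta\|_-^2=\av{\zeta,G\zeta}$. Note that $\av{(G\zeta)^2}\le\|\zeta\|_-^2$. We also use the weaker distance
\[
\dd(u,u')=\sup\{\av{u-u',f}:|f|\le1,\ \cE(f)\le1\}\le\min\{\av{|u-u'|},\sqrt2\,\|u-u'\|_-\}.
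\]

\subsection{Zero-range process on a weighted graph}

Fix $g:\mathbb N_0\to[0,\infty)$ with $g(0)=0$ and $g(k)>0$ for $k\ge1$. The zero-range process $(\eta_t)$ is the Markov chain on $\mathbb N_0^V$ with generator
\[
\cL F(\eta)=\sum_{x,y}c_{xy}\,\gamma(x)\,[F(\eta-\delta_x+\delta_y)-F(\eta)],\qquad \gamma(x):=g(\eta(x)).
\]
Let $g!(k)=g(1)\cdots g(k)$ and $Z(\vp)=\sum_k\vp^k/g!(k)$. We always assume that the radius of convergence $\vp_c$ of $Z$ is positive. If $Z(\vp)<\infty$, let
\[
\nu_\vp(k)=\frac{\vp^k}{Z(\vp)\,g!(k)},\qquad R(\vp)=\sum_k k\,\nu_\vp(k).
\]
The product measures $\nu_\vp^{\otimes V}$ are reversible, and $\nu_\vp[g(k)F(k-1)]=\vp\,\nu_\vp[F]$. The \emph{critical density} is $\rho_c=\sup_{\vp<\vp_c}R(\vp)$. Define
\[
\Phi=R^{-1}\ \text{ on }[0,\rho_c),\qquad \Phi=\vp_c\ \text{ on }[\rho_c,\infty).
\]
If $\rho_c<\infty$, then $\vp_c$ and $Z(\vp_c)$ are finite and $R(\vp_c)=\rho_c$. In all cases $\Phi$ is nondecreasing and locally Lipschitz, $\Phi(\rho)\to\vp_c$ as $\rho\to\infty$, and $\rho\mapsto\nu_{\Phi(\rho)}$ is continuous in total variation.

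If $g$ is bounded, then $\Phi$ is Lipschitz with constant $\|g\|_\infty$. Indeed,
\[
\vp^2=\mathrm{Cov}_{\nu_\vp}(g(k),k)^2\le\|g\|_\infty\,\vp\,\mathrm{Var}_{\nu_\vp}(k)=\|g\|_\infty\vp^2R'(\vp).
\]

\begin{example}
For $g(k)=1+b/k$ with $b>2$, and for $g(k)=1+b/k^s$ with $b>0$ and $0<s<1$, one has $\vp_c=1$ and $\rho_c<\infty$.
\end{example}

The nonlinear heat equation of the graph is the system of ordinary differential equations
\begin{equation}\label{eq:heat}
\partial_t\rho_t=\Delta\Phi(\rho_t),\qquad \rho_0:V\to[0,\infty).
\end{equation}
Since $\Phi$ is nondecreasing, it preserves mass and constant upper and lower bounds. Moreover $\av{|\rho_t-\rho'_t|}$ is nonincreasing for any two solutions.

\subsection{Hydrodynamics and local ergodicity}

Consider a sequence of weighted graphs $(V_N,c^N)$. We often drop the index $N$.

\begin{assumption}\label{ass:1}
$\lim_{N\to\infty}\bk_N=0$.
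\end{assumption}

For connected graphs with unit conductances sped up by a factor $\mathcal T_N$, Assumption \ref{ass:1} holds as soon as $|V_N|\to\infty$ and $\mathcal T_N\to\infty$; see \S\ref{sec:connected}. By comparison, \cite{Chen} requires $\mathcal T_N$ to be much larger than the volume.

\begin{definition}
The processes $\eta^N$ are in \emph{local equilibrium with profile} $\rho^N$ if
\[
\lim_{N\to\infty}\E\int_0^T\Big|\big\langle H^N_t,\ \psi(\eta^N_t)-\nu_{\Phi(\rho^N_t)}[\psi]\big\rangle\Big|\,dt=0
\]
for all $T>0$, all bounded $\psi:\mathbb N_0\to\mathbb R$, and all measurable $H^N:[0,T]\times V_N\to[-1,1]$.
\end{definition}

Our principal result concerns convergent rates.

\begin{theorem}[Hydrodynamics from arbitrary configurations]\label{thm:main}
Suppose that $g(k)\to\vp_c\in(0,\infty)$, and that Assumption \ref{ass:1} holds. Let $\eta_0^N$ be any configurations with $\sup_N\av{\eta_0^N}<\infty$. Let $\rho^N$ solve \eqref{eq:heat} with $\rho^N_0=\eta^N_0$, or more generally with $\|\eta_0^N-\rho_0^N\|_-\to0$. Then for every $T>0$,
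\begin{equation}\label{eq:main}
\lim_{N\to\infty}\sup_{t\le T}\E\,\|\eta^N_t-\rho^N_t\|_-^2=0,
\end{equation}
and $\eta^N$ is in local equilibrium with profile $\rho^N$.

Conversely, for such $g$, if these two conclusions hold for $\eta_0^N=\rho_0^N\equiv1$, then Assumption \ref{ass:1} holds.
\end{theorem}

For unbounded rates we need the usual bound on the initial entropy. We express it through
\[
S(\eta)=\av{\eta+\log_+g!(\eta)}.
\]
When $g$ is bounded, $S(\eta)$ is comparable to $\av\eta$.

\begin{theorem}[Hydrodynamics for unbounded rates]\label{thm:unbounded}
Suppose that $\vp_c=\infty$, and that Assumption \ref{ass:1} holds. Suppose also that either
\begin{enumerate}
\item[(a)] $\sup_{k\ge1} g(k)/k<\infty$, or
\item[(b)] the graphs are connected, and the spectral gaps of the random walks are bounded away from $0$.
\end{enumerate}
Let $\rho^N$ solve \eqref{eq:heat}. Assume that $S(\eta_0^N)$ and $\|\rho_0^N\|_\infty$ are bounded, and that $\dd(\eta_0^N,\rho_0^N)\to0$. Then $\E\,\dd(\eta^N_t,\rho^N_t)\to0$ for every $t$, and $\eta^N$ is in local equilibrium with profile $\rho^N$.
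\end{theorem}

Case (b) places no restriction on the growth or regularity of $g$ beyond $\vp_c=\infty$.

Next we state the superexponential estimate asked for in \cite{Chen}. It is phrased in terms of the local jump rate. In the presence of condensates the corresponding statement for the local density is false; see \S\ref{sec:sparse}. Define
\begin{equation}\label{eq:hp}
\hp^{\epsilon,L}(\eta)=P_\epsilon\big(\gamma\one_{\{\eta\le L\}}\big).
\end{equation}
For finitely supported $\psi$, let $\tilde\psi(\vp)=\nu_\vp[\psi]$ for $\vp<\vp_c$, and $\tilde\psi(\vp)=\tilde\psi(\vp_c-)$ for $\vp\ge\vp_c$.

\begin{theorem}[Local ergodicity in the zero-range process]\label{thm:ergodic}
Let $g$ be any rate with $\vp_c>0$. Under Assumption \ref{ass:1}, for all finitely supported $\psi$ and all $A,T,\delta>0$,
\[
\limsup_{L\to\infty}\limsup_{\epsilon\downarrow0}\limsup_{N\to\infty}\sup_{\eta_0,H}\frac1{|V_N|}\log\mathbb P_{\eta_0}\bigg\{\int_0^T\Big|\big\langle H,\psi(\eta_t)-\tilde\psi(\hp^{\epsilon,L}(\eta_t))\big\rangle\Big|\,dt>\delta\bigg\}=-\infty,
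\]
where the supremum is over $S(\eta_0)\le A$ and $H:V_N\to[-1,1]$.
\end{theorem}

\subsection{Scaling limits}

Now let each $V_N$ be a subset of a compact metric space $X$. Let $m$ be a probability measure on $X$, and let $(T_t)$ be a strongly continuous symmetric Markov semigroup on $L^2(m)$ with generator $\Delta_X$.

\begin{assumption}\label{ass:2}
(i) For each $t>0$, the joint law at times $0$ and $t$ of the stationary walk on $V_N$ converges weakly to $m(dx)T_t(x,dy)$, and this limit does not charge the diagonal.

(ii) For each $f$ in a dense subset of $C(X)$ there are $f_N:V_N\to\mathbb R$ with $\max_{V_N}|f_N-f|\to0$ and $\sup_N\cE_N(f_N)<\infty$.
\end{assumption}

A bounded measurable $\rho\ge0$ is a \emph{weak solution} of $\partial_t\rho=\Delta_X\Phi(\rho)$ if, for all $t$ and all $f$ in the domain of $\Delta_X$,
\[
m[\rho_tf]=m[\rho_0f]+\int_0^t m[\Phi(\rho_s)\Delta_Xf]\,ds.
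\]

\begin{theorem}[Hydrodynamic limit]\label{thm:limit}
Let Assumption \ref{ass:2} hold. Suppose that $g$ has a finite positive limit, or that $\vp_c=\infty$ and (a) or (b) of Theorem \ref{thm:unbounded} holds. Let $\rho_0\in C(X)$ be nonnegative. Let $\eta_0^N$ be random, with $S(\eta_0^N)$ tight and $\dd(\eta_0^N,\rho_0|_{V_N})\to0$ in probability. Then there is a unique weak solution $\rho$ started from $\rho_0$, and for all $t\ge0$ and $f\in C(X)$,
\[
\av{\eta_t^N,f}\longrightarrow m[\rho_tf]\quad\text{in probability}.
\]
\end{theorem}

The profile $\rho_0$ may exceed $\rho_c$. The condition on $\dd$ holds whenever the $\eta_0^N(x)$ are independent and uniformly integrable with means $\rho_0(x)$. To see this, truncate at level $M$ and use
\[
\E\,\|\eta_0\wedge M-\E[\eta_0\wedge M]\|_-^2\le M^2\bk .
\]

\section{Local ergodicity: Proof of Theorem \ref{thm:ergodic}}\label{sec:ergodic}

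\subsection{The moving particle lemma}

Let $\mu$ be a finitely supported probability measure on $\mathbb N_0^V$. For each configuration $\xi$, define a function $q_\xi$ on $V$ by $q_\xi(x)=g(\xi(x)+1)\,\mu(\xi+\delta_x)$. Then
\begin{equation}\label{eq:q}
\sum_\xi q_\xi(x)F(\xi)=\mu[\gamma(x)F(\eta-\delta_x)].
\end{equation}
Set
\[
I(\mu)=\sum_\xi\cE(\sqrt{q_\xi}).
\]

Fix $\vp_0\in(0,\vp_c)$, and put $\nu=\nu_{\vp_0}^{\otimes V}$ and $f=d\mu/d\nu$. Then $q_\xi(x)=\vp_0\nu(\xi)f(\xi+\delta_x)$, and hence $nI(\mu)=\nu[\sqrt f(-\cL\sqrt f)]$. This is the representation used in \cite{HS}.

If $S(\eta_0)\le A$, then $\nu(\eta_0)\ge e^{-C_An}$. The standard entropy production bound \cite[Appendix 1]{KL} therefore shows that the law $\mu_t$ of $\eta_t$ satisfies
\begin{equation}\label{eq:entropy}
\mathrm{Ent}(\mu_t\,|\,\nu)\le C_An,\qquad \int_0^\infty I(\mu_t)\,dt\le C_A.
\end{equation}

\begin{lemma}[Averaged moving particle lemma]\label{lem:MPL}
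For every $\epsilon>0$,
\[
\frac1n\sum_{x,y}P_\epsilon(x,y)\sum_\xi\Big(\sqrt{q_\xi(x)}-\sqrt{q_\xi(y)}\Big)^2\le2\epsilon I(\mu).
\]
\end{lemma}

\begin{proof}
Apply the operator inequality $1-P_\epsilon\le-\epsilon\Delta$ to each $\sqrt{q_\xi}$.
\end{proof}

Write $p_\epsilon=n^{-1}\sum_xP_\epsilon(x,x)$. The spectral theorem and the maximum principle give, for $\epsilon\le1$,
\begin{equation}\label{eq:trace}
1/n\le p_\epsilon\le\bk/\epsilon,\qquad P_\epsilon(x,y)\le P_\epsilon(y,y).
\end{equation}

A \emph{field} is a map $F:\mathbb N_0^V\to\mathbb R^V$. We call it \emph{$b$-tame} if
\[
\sum_x|F_x(\eta+\delta_y)-F_x(\eta)|\le b\quad\text{for all }\eta\text{ and }y.
\]
Write $F^\flat_x(\eta)=F_x(\eta-\delta_x)$. This is always multiplied by $\gamma(x)$, so its value when $\eta(x)=0$ is irrelevant.

\begin{lemma}\label{lem:GNZ}
Let $L\in\mathbb N\cup\{\infty\}$ be such that $g_L:=1+\sup_{k\le L}g(k)$ is finite. Put $\hp=\hp^{\epsilon,L}$ and $s=P_\epsilon\one_{\{\eta<L\}}$. Let $F$ be $b$-tame, with $F_x(\eta)=0$ whenever $\eta(x)\ge L$. Then, with an absolute constant $C$,
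\[
\big|\mu[\av{\gamma s,F^\flat}-\av{\hp,F}]\big|\le Cg_L(1+b)\,\big(\epsilon I(\mu)+p_\epsilon\big)^{1/2}\big(1+\mu[\av{F^2}]\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Consider
\[
D=\frac1n\sum_{x,y}P_\epsilon(x,y)\sum_\xi[q_\xi(x)-q_\xi(y)]\,F_x(\xi)\one_{\{\xi(y)<L\}},
\]
and let $\Lambda=\mu[\av{(|F|+b)^2}]$.

By \eqref{eq:q}, the part of $D$ containing $q_\xi(x)$ agrees with $\mu[\av{\gamma s,F^\flat}]$ except in the terms $y=x$. These cause an error of at most $g_L(p_\epsilon\Lambda)^{1/2}$. The part containing $q_\xi(y)$ is, up to its sign,
\[
\mu\Big[\frac1n\sum_{x,y}P_\epsilon(x,y)\gamma(y)\one_{\{\eta(y)\le L\}}F_x(\eta-\delta_y)\Big].
\]
By tameness and \eqref{eq:trace}, this is within $g_Lbp_\epsilon$ of $\mu[\av{\hp,F}]$.

Finally, factor $q_\xi(x)-q_\xi(y)$ as a difference of squares. The Cauchy--Schwarz inequality, Lemma \ref{lem:MPL} and \eqref{eq:q} give $D^2\le2\epsilon I(\mu)\cdot4g_L\Lambda$.
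\end{proof}

\subsection{Identification of local limits}

Fix $T>0$. On each graph take probability measures $(\mu_t^N)_{t\le T}$ supported on $\{\av\eta\le A\}$. Take also $\epsilon_N\in(0,1]$ and $L_N\to\infty$ such that
\begin{equation}\label{eq:scales}
g_{L_N}^4\Big(\epsilon_N\int_0^TI(\mu^N_t)\,dt+p_{\epsilon_N}\Big)\longrightarrow0.
\end{equation}
We allow $L_N=\infty$ if $g$ is bounded. Let $\hp=\hp^{\epsilon_N,L_N}$.

Under $\bP$, choose $t\in[0,T]$ and $x\in V_N$ uniformly, and then choose $\eta$ with law $\mu_t^N$. A field, which may depend on $N$ and $t$, becomes a random variable by evaluation at $x$. Thus $\bE[F]=T^{-1}\int_0^T\mu^N_t[\av{F}]\,dt$.

Call a field $Y$ \emph{slow} if it is $Cg_{L_N}$-tame and
\[
\frac1n\sum_x\sup_{t,\eta}|Y_x(\eta+\delta_x)-Y_x(\eta)|\longrightarrow0.
\]
Deterministic fields are slow, and so is $\hp$. By \eqref{eq:trace}, the spatial average of any $Cg_{L_N}$-tame field is slow. Under Assumption \ref{ass:1}, $G\eta$ is slow.

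\begin{proposition}\label{prop:local}
Let $Y$ be a finite collection of slow fields which is tight under $\bP$. Then $(\eta,\hp,Y)$ is tight. In every subsequential limit $(k,\vp,Y)$ we have $Z(\vp)<\infty$ almost surely, and the conditional law of $k$ given $(\vp,Y)$ is $\nu_\vp$. In particular $\vp\le\vp_c$ and $E[R(\vp)]=E[k]\le A$.
\end{proposition}

\begin{proof}
Fix $j\in\mathbb N_0$ and a bounded Lipschitz function $\Psi$. Apply Lemma \ref{lem:GNZ} to the $Cg_{L_N}$-tame field $\one_{\{\eta=j\}}\Psi(\hp,Y)$. We have $\bE[1-s]\le A/L_N$. Since $\hp$ and $Y$ are slow, it follows that
\[
g(j+1)\,\bE[\Psi(\hp,Y);\eta=j+1]-\bE[\hp\,\Psi(\hp,Y);\eta=j]\longrightarrow0.
\]
The variable $\eta$ is tight because $\bE[\eta]\le A$. The choice $\Psi=1$ then shows that $\hp$ is tight. For compactly supported $\Psi$ we can pass to the limit, and we obtain
\[
g(j+1)P(k=j+1\mid\vp,Y)=\vp\,P(k=j\mid\vp,Y),\qquad j\ge0.
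\]
A probability measure on $\mathbb N_0$ satisfies this recursion only if $Z(\vp)<\infty$, and it then equals $\nu_\vp$.
\end{proof}

In \S\ref{sec:bounded} and \S\ref{sec:unbounded}, $\mu_t^N$ is the law of $\eta_t^N$ and $\epsilon_N=\bk_N^{1/2}$. We take $L_N=\infty$ if $g$ is bounded, and let $L_N\to\infty$ slowly otherwise. Then \eqref{eq:scales} follows from \eqref{eq:entropy} and \eqref{eq:trace}.

\begin{corollary}\label{cor:LE}
In this situation, let $\rho^N$ be solutions of \eqref{eq:heat} of bounded mass. If $\hp-\Phi(\rho^N)\to0$ in $\bP$-probability for every $T$, then $\eta^N$ is in local equilibrium with profile $\rho^N$.
\end{corollary}

\begin{proof}
The spatially constant field $Y=\av{H,\psi(\eta)-\nu_{\Phi(\rho)}[\psi]}$ is bounded and slow, and
\[
\bE[Y^2]=\bE\big[YH(\psi(\eta)-\nu_{\Phi(\rho)}[\psi])\big].
\]
Proposition \ref{prop:local}, applied to $(Y,H,\rho)$, shows that the right side tends to $0$.
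\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ergodic}]
Let $U=|\av{H,\psi(\eta)-\tilde\psi(\hp^{\epsilon,L})}|$, and let $\theta>0$. Use $\nu(\eta_0)\ge e^{-C_An}$, the exponential Chebyshev inequality and the Feynman--Kac formula. They bound the normalized logarithm in the theorem by
\[
C_A-\theta\delta+T\sup_\mu\{\theta\mu[U]-I(\mu)\},
\]
where $\mu$ ranges over probability measures on $\{\av\eta\le A\}$. Since $U$ is bounded and $\theta$ is arbitrary, it suffices to prove the following. For each $C'$, the supremum of $\mu[U]$ over $H$ and over $I(\mu)\le C'$ vanishes in the iterated limit.

Suppose not. By \eqref{eq:trace} and Assumption \ref{ass:1}, we can choose a diagonal sequence which satisfies \eqref{eq:scales}, with $\mu_t^N=\mu^N$, and along which $\mu^N[U]$ stays away from $0$. Let $\psi^*$ be a Lipschitz function with $\|\psi^*-\tilde\psi\|_\infty\le\delta'\le1$, and put $Y=\av{H,\psi(\eta)-\psi^*(\hp)}$. This field is bounded and slow. By Proposition \ref{prop:local}, every limit point of $\mu^N[Y^2]$ has the form
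\[
E[YH(\tilde\psi(\vp)-\psi^*(\vp))]\le C\delta'.
\]
Since $U\le|Y|+\delta'$ and $\delta'$ is arbitrary, this is a contradiction.
\end{proof}

\section{Convergent rates: Proof of Theorem \ref{thm:main}}\label{sec:bounded}

\subsection{The It\^o correction}

Let
\[
r_{xy}=n\|\delta_x-\delta_y\|_-^2=\kappa(x)+\kappa(y)-2G(x,y),\qquad r(x)=\sum_yc_{xy}r_{xy}.
\]
The next lemma is a local form of Foster's theorem on effective resistances.

\begin{lemma}\label{lem:foster}
We have $r=\Delta\kappa+2(1-\kappa)$. Consequently $\av r\le2$ and $\av{\kappa,r}+\cE(\kappa)\le2\bk$.
\end{lemma}

\begin{proof}
Write $r_{xy}=[\kappa(y)-\kappa(x)]-2[G(y,x)-G(x,x)]$, and use $\Delta G=G-1$.
\end{proof}

Put $\zeta=\eta-\rho$ and $w=\Phi(\rho)$. A direct computation with the generator gives
\begin{equation}\label{eq:ito}
\frac d{dt}\E\|\zeta\|_-^2=2\E\av{G\zeta-\zeta,\gamma-w}+\E\av{\gamma,r}.
\end{equation}
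Since $\cL\av{\eta,\kappa}=\av{\gamma,\Delta\kappa}$, the irregular part of $r$ contributes only a time derivative:
\begin{equation}\label{eq:wick}
\frac d{dt}\E\big[\|\zeta\|_-^2-\av{\eta,\kappa}\big]=2\E\av{G\zeta-\zeta,\gamma-w}+2\E\av{\gamma,1-\kappa}.
\end{equation}
We also need a formula for functionals which are not quadratic. Gradients are taken with respect to $\av{\cdot,\cdot}$.

\begin{lemma}\label{lem:chain}
Let $g$ be bounded. Let $\Theta\in C^1(\mathbb R^V)$ have gradient $h$, and suppose that $\|h(u)-h(u')\|_+\le b\|u-u'\|_-$ for all $u,u'$. Then
\[
\big|\mu[\cL\Theta]-\mu[\av{\gamma,(\Delta h)^\flat}]\big|\le b\,\big(8\|g\|_\infty\bk\,I(\mu)\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Write $n[\Theta(\xi+\delta_x)-\Theta(\xi)]=h_x(\xi)+e_\xi(x)$. By \eqref{eq:q},
\[
\mu[\cL\Theta]=\sum_\xi\av{q_\xi,\Delta h(\xi)+\Delta e_\xi}=\mu[\av{\gamma,(\Delta h)^\flat}]-\sum_\xi\cE(q_\xi,e_\xi).
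\]
Moreover,
\[
e_\xi(x)-e_\xi(y)=n\int_0^1\av{h(\xi+s\delta_x+(1-s)\delta_y)-h(\xi),\ \delta_x-\delta_y}\,ds.
\]
Since $n\|\delta_x\|_-^2=\kappa(x)$, the square of this is at most $b^2(\kappa(x)+\kappa(y))r_{xy}$. Also $\sum_\xi(\sqrt{q_\xi(x)}+\sqrt{q_\xi(y)})^2\le4\|g\|_\infty$. By the Cauchy--Schwarz inequality,
\[
\Big(\sum_\xi\cE(q_\xi,e_\xi)\Big)^2\le I(\mu)\cdot4\|g\|_\infty b^2\av{\kappa,r}.
\]
Lemma \ref{lem:foster} finishes the proof.
\end{proof}

\subsection{An obstacle problem}

Identity \eqref{eq:wick} contains the term $\av{\rho,\gamma-w}$. Suppose that $\rho$ has a positive fraction of its mass on $o(n)$ vertices. Proposition \ref{prop:local} says nothing about these vertices. If $\eta$ is small there, then $\gamma$ may exceed $\vp_c$, and the term has the wrong sign.

We will add a functional whose drift moves this mass onto a function bounded by a multiple of $1+\eta$. Where $\eta$ is large, $\gamma$ is close to $\vp_c$. Where $\eta$ is bounded, so is the new weight, and Proposition \ref{prop:local} applies. The operation is a discrete partial balayage; compare \cite{GS}.

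For $z\in\mathbb R^V$ let
\[
J(z)=\max_{v\ge0}\big\{\av{z,v}-\tfrac12\|v\|_+^2\big\}.
\]
Let $v=v(z)$ be the maximizer, and put $\lambda=\lambda(z)=(1-\Delta)v-z$.

\begin{lemma}\label{lem:obstacle}
\begin{enumerate}
\item[(i)] $J$ is nondecreasing and $C^1$, with gradient $v$. We have $J(z)=\frac12\|v\|_+^2\le\frac12\|z\|_-^2$ and $\|v(z)-v(z')\|_+\le\|z-z'\|_-$.
\item[(ii)] $\lambda\ge0$ and $\lambda v=0$.
\item[(iii)] $\av{|v(z)-v(z')|+|\lambda(z)-\lambda(z')|}\le\av{|z-z'|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $v$ is the projection of $Gz$ onto the cone of nonnegative functions in the norm $\|\cdot\|_+$. This gives (i), and (ii) is the optimality condition.

For (iii), put $u=v(z)-v(z')$ and $\ell=\lambda(z')-\lambda(z)$. Then $u+\ell-\Delta u=z-z'$. By (ii), $u$ and $\ell$ never have opposite signs. Hence $s=\operatorname{sign}(u+\ell)$ equals the sign of $u$ wherever $u\neq0$, so $\cE(s,u)\ge0$. Multiply the equation by $s$ and average.
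\end{proof}

Fix $K>0$ and $a\in(0,\frac12]$, and define
\[
\Theta_t(\eta)=\tfrac12\|\eta-\rho_t\|_-^2-aJ(\rho_t-K-\eta/a).
\]
From now on $v=v(\rho_t-K-\eta/a)$. For $\eta\ge0$ we have $\rho-K-\eta/a\le-\zeta$. Lemma \ref{lem:obstacle}(i) therefore gives
\begin{equation}\label{eq:equiv}
\|v\|_+\le\|\zeta\|_-,\qquad \tfrac14\|\zeta\|_-^2\le\Theta_t(\eta)\le\tfrac12\|\zeta\|_-^2.
\end{equation}
The gradient of $\Theta_t$ is $h=G\zeta+v$. It satisfies the hypothesis of Lemma \ref{lem:chain} with $b=1+1/a$. By \eqref{eq:heat},
\begin{equation}\label{eq:dt}
\partial_t\Theta_t=-\av{G\zeta+av,\Delta w}=-\av{G\zeta-\zeta,w}+a\cE(v,w).
\end{equation}

Let $\sigma=(\rho-K)_+-(1-\Delta)v$. Then
\begin{equation}\label{eq:sigma}
\Delta h=h+B,\quad\text{where } B=\rho\wedge K-\eta+\sigma,\qquad\text{and}\qquad 0\le\sigma\le K+\eta/a.
\end{equation}
To check the bounds, note that $\sigma=(K-\rho)_++\eta/a-\lambda$. This gives the upper bound everywhere, and the lower bound where $v>0$. Where $v=0$ we have $(1-\Delta)v\le0$, so again $\sigma\ge0$.

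By Lemma \ref{lem:obstacle}(iii), the fields $h$ and $B$ are $C/a$-tame.

\subsection{Finishing the proof}

Let $A$ bound the masses of $\eta$ and $\rho$. The right side of \eqref{eq:ito} is bounded, because $\av{|G\zeta-\zeta|}\le4A$ and $\av r\le2$. So the functions $t\mapsto\E\|\zeta^N_t\|_-^2$ are uniformly Lipschitz. To prove \eqref{eq:main}, it suffices to show that
\[
W(t):=\limsup_{N\to\infty}\E\|\zeta^N_t\|_-^2
\]
vanishes for each $t$. The same bound and \eqref{eq:equiv} show that $\bE[h^2+v^2]$ is bounded.

Fix $T$. Take any subsequence along which $(\eta,\hp,\rho)$ converges in law under $\bP$, and call the limit $(k,\vp,\rho)$. Integrating Lemma \ref{lem:chain} and \eqref{eq:dt} in time, and using \eqref{eq:entropy}, we get
\begin{equation}\label{eq:step0}
T^{-1}\E[\Theta_T(\eta_T)]=\bE\big[\gamma(\Delta h)^\flat-(G\zeta-\zeta)w\big]+\frac aT\int_0^T\E[\cE(v,w)]\,dt+o(1).
\end{equation}

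\emph{Replacement of the jump rate.} For an integer $M\ge K$, let
\[
\vp^*=\hp\,\one_{\{\eta<M\}}+\vp_c\one_{\{\eta\ge M\}}.
\]
Since $|B|\le2(K+\eta/a)$, the field $B\one_{\{\eta<M\}}$ is bounded and tame, uniformly in $N$. Apply Lemma \ref{lem:GNZ}, with $L=\infty$, to this field and to $h$. We find
\[
\bE[\gamma(\Delta h)^\flat]=\bE[\hp h]+\bE[\hp B;\eta<M]+\bE[\gamma B^\flat;\eta>M]+o(1).
\]
The three expectations on the right add up to $\bE[\vp^*\Delta h]$, with an error of at most
\[
C\bE[|h|;\eta\ge M]+C\bE[|B|;\eta=M]+\sup_{j>M}|g(j)-\vp_c|\,\bE|B|+\frac Ca\bP(\eta>M).
\]
This error vanishes as $N\to\infty$ and then $M\to\infty$. For the second term we use $MP(k=M)\to0$, which holds because $E[k]<\infty$.

\emph{The sign of the drift.} We have $\av{\Delta v}=0$ and $\Delta v=v+\sigma-(\rho-K)_+$. Therefore
\begin{equation}\label{eq:four}
\begin{split}
\av{\vp^*,\Delta h}-\av{G\zeta-\zeta,w}={}&\av{v+\sigma,\vp^*-\vp_c}+\av{(\rho-K)_+,\vp_c-w}\\
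&-\av{\eta-\rho\wedge K,\vp^*-w}+\av{G\zeta,\vp^*-w}.
\end{split}
\end{equation}
Put $\omega_K=\vp_c-\Phi(K)$, $c=1/\|g\|_\infty$ and $D=E[(\vp-\Phi(\rho))^2]$. We estimate the means of the four terms as $N\to\infty$ and then $M\to\infty$. From here on, the constants $C$ do not depend on $K$, $a$ or $M$.

By \eqref{eq:sigma}, the mean of the first term is at most $\bE[(v+K+M/a)(\hp-\vp_c)_+]$. This tends to $0$, because $\hp$ is bounded, $\vp\le\vp_c$, and $\bE[v^2]$ is bounded.

The second term is at most $A\omega_K$.

For the third term, note that $(\eta-\rho\wedge K)(\vp^*-w)\ge0$ on $\{\eta\ge M\}$. By Proposition \ref{prop:local}, the mean of this product over $\{\eta<M\}$ converges to
\[
E[(R(\vp)-\rho\wedge K)(\vp-\Phi(\rho))]\ge cE[(\vp-\Phi(\rho\wedge K))^2]-2A\omega_K\ge cD-C\omega_K.
\]
Here we used that $\vp=\Phi(R(\vp))$, and that $\Phi$ is nondecreasing and $1/c$-Lipschitz.

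The mean of the fourth term is at most $\frac1{2c}\bE[(G\zeta)^2]+\frac c2\bE[(\vp^*-w)^2]$, and the last expectation tends to $D$.

\emph{Conclusion.} We have $\frac d{dt}\av{\int_0^{\rho_t}\Phi}=-\cE(w)$, so $\int_0^T\cE(w)\,dt\le A\vp_c$. Also $\cE(v,w)\le\|\zeta\|_-^2+\cE(w)$. Combining these bounds with \eqref{eq:equiv}, \eqref{eq:step0} and \eqref{eq:four}, we obtain along our subsequence
\[
\tfrac14\limsup_N\E\|\zeta_T\|_-^2+\tfrac12cTD\le C\int_0^TW(t)\,dt+C(a+T\omega_K).
\]
Let $a\downarrow0$ and $K\to\infty$. We may choose the subsequence so that it realizes $W(T)$. Hence $W(T)\le C\int_0^TW$ for all $T$, and so $W\equiv0$.

The same inequality now gives $D=0$ along every subsequence. Local equilibrium follows from Corollary \ref{cor:LE}.

\emph{The converse.} Let $\eta_0=\rho\equiv1$, so that $w=\Phi(1)>0$, and assume the two conclusions. By Lemma \ref{lem:foster}, $\|\kappa\|_+^2\le3$. Hence $\E\av{\eta_T-\eta_0,\kappa}=\E\av{\zeta_T,\kappa}\to0$. Integrating \eqref{eq:wick} gives
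\[
\int_0^T\E\av{\gamma,\kappa}\,dt+\int_0^T\E\av{Q(\eta)}\,dt\longrightarrow0,\qquad Q(j)=(j-1)(g(j)-w)-g(j).
\]
We have $\nu_w[Q]=0$ and $\liminf_jQ(j)/j\ge0$. Apply local equilibrium to $Q\one_{[0,M]}$ and let $M\to\infty$. This shows that the second integral has a nonnegative lower limit. By local equilibrium with $\psi=g$ and $H=\kappa$, the first integral equals $Tw\bk+o(1)$. Thus $\bk\to0$. \qed

\section{Unbounded rates: Proof of Theorem \ref{thm:unbounded}}\label{sec:unbounded}

We first split a difference which is small in $\dd$ into a part of small energy and a part of small mass.

\begin{lemma}\label{lem:split}
Let $\eta_0,\rho_0\ge0$ satisfy $\dd(\eta_0,\rho_0)\to0$. Then $\eta_0-\rho_0=\zeta'+\lambda$, where $\|\zeta'\|_-\to0$, $\av{|\lambda|}\to0$ and $-\rho_0\le\lambda\le\eta_0$.
\end{lemma}

\begin{proof}
Let $f$ maximize $\av{\eta_0-\rho_0,f}-\frac12\|f\|_+^2$ subject to $|f|\le1$, and put $\zeta'=(1-\Delta)f$. Then $\lambda=0$ where $|f|<1$. Where $f=1$, both $\lambda$ and $\zeta'$ are nonnegative. Where $f=-1$, both are nonpositive. This gives the pointwise bounds on $\lambda$. It also gives
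\[
\|f\|_+^2+\av{|\lambda|}=\av{\eta_0-\rho_0,f}\le\dd(\eta_0,\rho_0)\max(1,\|f\|_+).
\]
Since $\|\zeta'\|_-=\|f\|_+$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unbounded}]
Let $K$ bound $\rho^N$. Since \eqref{eq:heat} is an $L^1$ contraction, we may replace $\rho_0$ by $\rho_0-\lambda_-$. Color $\lfloor\lambda_+(x)\rfloor$ of the particles at $x$ red, and color the others blue. Denote the blue configuration by $\beta$. Then
\[
\av{\eta_0-\beta_0}\to0,\qquad\|\beta_0-\rho_0\|_-\to0.
\]

Put $\gamma'=\min\{g(\beta),g(\eta)\}$. Move a blue particle from $x$ to $y$ at rate $c_{xy}\gamma'(x)$, and a red particle at rate $c_{xy}(\gamma(x)-\gamma'(x))$. Each rate vanishes when the corresponding color is absent, and $\eta$ remains the zero-range process. The red mass is conserved, so $\bE[\eta-\beta]\to0$.

Since $\vp_c=\infty$, the measure $\nu_{\vp_0}$ has all exponential moments. By \eqref{eq:entropy} and the entropy inequality,
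\begin{equation}\label{eq:UI}
\lim_{M\to\infty}\sup_{N,t}\E\av{\eta_t\one_{\{\eta_t>M\}}}=0.
\end{equation}
In particular $\E\av{\beta_t,\kappa}\to0$ uniformly in $t$.

\emph{Case (a).} Put $\zeta=\beta-\rho$, $h=G\zeta$ and $w=\Phi(\rho)$. The computation behind \eqref{eq:wick} gives
\begin{equation}\label{eq:blue}
\frac d{dt}\E\big[\|\zeta\|_-^2-\av{\beta,\kappa}\big]\le-2\E\av Q,\qquad Q=\gamma'(\beta-1-\rho-h)-w(\beta-\rho-h).
\end{equation}
We claim that
\begin{equation}\label{eq:lower}
Q\ge-C(1+\beta+h^2).
\end{equation}
If $\beta<2K+2$, this holds because $\gamma'\le g(\beta)$ is bounded. Otherwise the first term of $Q$ is at least $\gamma'(\beta/2-h)$. This is negative only if $\beta<2h$, and then $\gamma'\le Ch$. The claim follows. By \eqref{eq:blue}, \eqref{eq:lower} and Gronwall's lemma, $\E\|\zeta_t\|_-^2$ is bounded on bounded time intervals.

The field $h$ differs from the slow field $G(\eta-\rho)$ by a term which vanishes in $L^1(\bP)$. So Proposition \ref{prop:local} applies to any subsequential limit $(k,\vp,\rho,h)$ of $(\eta,\hp,\rho,h)$.

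On $\{\beta>M\}$ we use \eqref{eq:UI} and \eqref{eq:lower}. On $\{\beta\le M\}$ we use that $\bP(\beta\ne\eta)\to0$ and that $\bE[h^2]$ is bounded, to get
\[
\bE[Q;\beta\le M]\longrightarrow E\big[g(k)(k-1-\rho-h)-w(k-\rho-h);\,k\le M\big].
\]
The limiting integrand also satisfies \eqref{eq:lower}, with $k$ in place of $\beta$. Fatou's lemma as $M\to\infty$ now gives
\[
\liminf_N\bE[Q]\ge E[(\vp-w)(R(\vp)-\rho-h)]-C\limsup_N\bE[h^2].
\]

Under (a) we have $\Phi(u)\le Cu$. Since $\Phi$ is locally Lipschitz and $\rho\le K$, it follows that $|\vp-w|\le C|R(\vp)-\rho|$. Therefore
\[
(\vp-w)(R(\vp)-\rho-h)\ge\tfrac12(\vp-w)(R(\vp)-\rho)-Ch^2.
\]
Put $W(t)=\limsup_N\E\|\zeta_t\|_-^2$. Along the subsequence, \eqref{eq:blue} yields
\[
\limsup_N\E\|\zeta_T\|_-^2+T\,E[(\vp-\Phi(\rho))(R(\vp)-\rho)]\le C\int_0^TW(t)\,dt.
\]
As in \S\ref{sec:bounded}, this forces $W\equiv0$ and $\vp=\Phi(\rho)$. Since $\dd(\eta_t,\rho_t)\le\sqrt2\|\zeta_t\|_-+\av{\eta_t-\beta_t}$, the first conclusion follows. The second follows from Corollary \ref{cor:LE}.

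\emph{Case (b).} Let $\Pi$ be the projection onto constants. In the definitions of $\|\cdot\|_-$ and $\kappa$, replace $G$ by $G_0=(\Pi-\Delta)^{-1}$. By the gap assumption, $G\le G_0\le CG$ as quadratic forms. So the norm and $\kappa$ change by at most a bounded factor.

Now $\Delta G_0=\Pi-1$, and the identity of Lemma \ref{lem:foster} becomes $r=\Delta\kappa+2(1-1/n)$. Hence \eqref{eq:blue} holds with $h=\av\zeta$, which is a deterministic constant tending to $0$. Once $|h|\le1$, the bound \eqref{eq:lower} holds without any growth condition. In the limit $h=0$, so the bound on $|\vp-w|$ is not needed. The rest of the proof is unchanged.
\end{proof}

\section{Passage to the continuum: Proof of Theorem \ref{thm:limit}}\label{sec:limit}

\emph{Reduction to the graph equation.} The diagonal of $X\times X$ is closed, so Assumption \ref{ass:2}(i) implies Assumption \ref{ass:1}. Let $\rho^N$ solve \eqref{eq:heat} with initial value $\rho_0|_{V_N}$.

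Theorems \ref{thm:main} and \ref{thm:unbounded} hold for every admissible deterministic sequence, so we may condition on $\eta_0^N$. When $g$ converges, we apply Theorem \ref{thm:main} to the initial profile $\rho_0+\lambda$ given by Lemma \ref{lem:split}, and then use the $L^1$ contraction. In all cases $\dd(\eta_t^N,\rho_t^N)\to0$ in probability.

By Assumption \ref{ass:2}(ii) and the tightness of the mass, $\av{\eta_t^N-\rho_t^N,f}\to0$ in probability for each $f\in C(X)$. It remains to prove that $\rho^N$ converges. We use Minty's monotonicity method.

\emph{Uniqueness.} Write $G=(1-\Delta_X)^{-1}$ on $X$, and use the same notation for norms and inner products as on the graphs. Only bounded solutions occur, so we may modify $\Phi$ to be nondecreasing and Lipschitz on $\mathbb R$. For large $b$, the map
\[
\mathcal Au=bGu+2(1-G)\Phi(u)
\]
is monotone in $L^2$, both on each graph and on $X$. This follows from $\av{u-u',\Phi(u)-\Phi(u')}\ge c\av{(\Phi(u)-\Phi(u'))^2}$ and $\av{(G\zeta)^2}\le\av{\zeta,G\zeta}$.

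Suppose that $\rho$ and $w$ are bounded, and that
\begin{equation}\label{eq:linear}
G\rho_t=G\rho_0+\int_0^t(G-1)w_s\,ds.
\end{equation}
Then $\rho$ is weakly continuous in $t$. The identity $\|\rho_t\|_-^2-\|\rho_s\|_-^2=\av{\rho_t+\rho_s,G(\rho_t-\rho_s)}$ gives
\begin{equation}\label{eq:energy}
\int_0^Te^{-bt}\av{\rho_t,\,bG\rho_t+2(1-G)w_t}\,dt=\|\rho_0\|_-^2-e^{-bT}\|\rho_T\|_-^2.
\end{equation}
Weak solutions are exactly the solutions of \eqref{eq:linear} with $w=\Phi(\rho)$. Applying \eqref{eq:energy} to the difference of two of them, we obtain
\begin{equation}\label{eq:stable}
\|\rho_t-\rho_t'\|_-^2\le e^{bt}\|\rho_0-\rho_0'\|_-^2.
\end{equation}
This proves uniqueness.

\emph{Convergence.} Say that uniformly bounded functions $u_N$ on $V_N$ converge \emph{weakly} to $u$ if $\av{u_N,f}\to m[uf]$ for all $f\in C(X)$. Say that they converge \emph{strongly} if also $\av{u_N^2}\to m[u^2]$. The inner product of a weakly convergent sequence with a strongly convergent one converges.

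By Assumption \ref{ass:2}(i), $G_Nf\to Gf$ strongly for each $f\in C(X)$. Here the norms converge because $G^2=\int_0^\infty te^{-t}T_t\,dt$.

The functions $t\mapsto\av{\rho_t^N,G_Nf}$ are uniformly Lipschitz, and $G(C(X))$ is dense in $L^2(m)$. So along a subsequence, $\rho_t^N\to\rho_t$ weakly for every $t$, and $\Phi(\rho^N)\to w$ weakly in space and time. The limits satisfy \eqref{eq:linear}.

We have $\|\rho_0^N\|_-\to\|\rho_0\|_-$. The formula $\|u\|_-^2=\sup_{f\in C(X)}\av{2u-f,Gf}$ shows that $\liminf\|\rho_T^N\|_-\ge\|\rho_T\|_-$. Use \eqref{eq:energy} on the graphs and on $X$, together with the monotonicity of $\mathcal A$ on the graphs. This gives
\[
\int_0^Te^{-bt}\av{\rho_t-u_t,\ bG\rho_t+2(1-G)w_t-\mathcal Au_t}\,dt\ge0
\]
for continuous $u$, and hence for all $u\in L^2$. Take $u=\rho\pm sf$ and let $s\downarrow0$. We get $(1-G)w=(1-G)\Phi(\rho)$, so $\rho$ is a weak solution. By uniqueness the whole sequence converges. \qed

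\section{Examples}\label{sec:examples}

\subsection{Connected graphs}\label{sec:connected}

Suppose that the edges with $c_{xy}\ge\mathcal T$ connect $V$, where $\mathcal T\ge1$. We have $\kappa(x)=\max\{u(x)^2:n\|u\|_+^2\le1\}$. For such a function $u$, take a set of $j$ vertices which contains $x$ and is connected by these edges. Some $y$ in this set has $u(y)^2\le1/j$, and $(u(x)-u(y))^2\le j/\mathcal T$. The choice $j=\min(n,\lceil\sqrt{\mathcal T}\rceil)$ gives
\[
\max_x\kappa(x)\le C\big(n^{-1}+\mathcal T^{-1/2}\big).
\]
So Assumption \ref{ass:1} holds at every diverging time scale on lattices, trees, Sierpinski carpets of any dimension, percolation clusters and Cayley graphs. Recurrence and degree bounds play no role.

\subsection{Euclidean lattices}

Let $V_N=(N^{-1}\mathbb Z/\mathbb Z)^d$, with $c_{xy}=N^2$ for neighbors. Assumption \ref{ass:2} and condition (b) of Theorem \ref{thm:unbounded} hold. Theorem \ref{thm:limit} therefore gives $\partial_t\rho=\Delta\Phi(\rho)$ on $\mathbb T^d$ for every $g$ with a limit in $(0,\infty]$.

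The initial configurations need not be random. By the discrete Rellich theorem, $\dd(\eta_0^N,\rho_0)\to0$ whenever the $\eta_0^N$ are uniformly integrable and their empirical measures converge to $\rho_0\,dx$.

\subsection{Strongly recurrent graphs}

Consider the cycle, or the level-$N$ Sierpinski gasket graph with conductances $5^N$. Assumption \ref{ass:2} and condition (b) hold. In addition, functions with $\|f\|_+\le1$ are uniformly bounded and equicontinuous; see \cite{BP,Kigami} for the gasket.

Let $g$ have a finite positive limit. Suppose only that the empirical measure of $\eta^N_0$ converges to a finite measure $\pi_0$, possibly with atoms. Choose continuous $u^j\ge0$ with $u^jm\to\pi_0$ weakly. By equicontinuity,
\[
\lim_{j\to\infty}\limsup_{N\to\infty}\|\eta_0^N-u^j\|_-=0.
\]
Since $\Phi$ is globally Lipschitz, \eqref{eq:stable} holds for all solutions of \eqref{eq:heat}. Let $u^j_t$ be the weak solution started from $u^j$. Theorem \ref{thm:main} and \S\ref{sec:limit} show that $\pi_t=\lim_ju^j_tm$ exists, and that the empirical measure of $\eta_t^N$ converges to it in probability. On these graphs, then, every initial measure determines a hydrodynamic limit.

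\subsection{Sparse condensates}\label{sec:sparse}

The last statement fails on the torus when $d\ge3$. Let $g$ be bounded, and place all the particles on $o(N^{d-2})$ sites, so as to approximate a given profile. Only $o(N^d)$ particles leave these sites in a bounded time. The profile does not move, and almost every site stays empty, although the entropy is $O(N^d)$. So the jump rate cannot be replaced by a function of the local density.

Theorem \ref{thm:main} still applies to such data. In the borderline case of order $N^{d-2}$ sites, it gives an equation in which the condensates evaporate at a finite rate. The new term is of the kind found by Cioranescu and Murat \cite{CM} for perforated domains. Let $\Gamma$ be the Green's function of $\mathbb Z^d$, normalized by $\sum_{y\sim x}[\Gamma(x)-\Gamma(y)]=\delta_0(x)$.

\begin{proposition}\label{prop:evap}
Let $d\ge3$, $g(k)\to\vp_c\in(0,\infty)$ and $\rho_c<\infty$. Let $N\to\infty$ along a sequence with divisors $\ell=\ell_N$ such that $N^2/(\ell^d\Gamma(0))\to\alpha\in(0,\infty)$. Let $\Sigma\subset V_N$ be the sublattice of spacing $\ell/N$.

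Suppose that $\eta^N_0(s)=\lfloor\ell^d\theta_0(s)\rfloor$ for $s\in\Sigma$, where $\theta_0\ge0$ is continuous. Suppose that off $\Sigma$ the $\eta_0^N$ are uniformly bounded and converge weakly to $u_0$. Then the empirical measure of $\eta_t^N$ converges in probability to $(u_t+\theta_t)\,dx$, where
\begin{equation}\label{eq:evap}
\partial_t(u+\theta)=\Delta\Phi(u),\qquad\theta_t=\Big(\theta_0-\alpha\int_0^t[\vp_c-\Phi(u_\tau)]\,d\tau\Big)_+.
\end{equation}
This system has a unique distributional solution with the given initial data, $u$ bounded, and $\Phi(u)\in L^2_{\rm loc}([0,\infty);H^1)$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:main}, it suffices to study the solution $\rho^N$ of \eqref{eq:heat} started from $\eta_0^N$. Let $K\ge\rho_c$ bound $\eta_0^N$ off $\Sigma$. Put
\[
u^N=\rho^N\wedge K,\qquad e^N=\rho^N-u^N,\qquad w^N=\Phi(\rho^N)=\Phi(u^N).
\]
Where $\rho^N\ge\rho_c$, the function $w^N$ attains its maximum $\vp_c$, so $\Delta w^N\le0$. Hence $e^N$ is nonincreasing in time and supported on $\Sigma$. Also $|\partial_te^N|\le CN^2\le C\ell^d$.

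It follows that $u^N$ is bounded and weakly equicontinuous in time. As before, $\int\cE(w^N)\,dt\le C$. Pass to a subsequence along which $u^N\to u$ and $w^N\to w$ weakly. The energy bound allows us to discard the high Fourier modes of $w^N$, so $\int\av{u^N,w^N}\,dt\to\iint uw$. By monotonicity, $w=\Phi(u)$.

We now identify the limit of $e^N$, working in lattice units. Let $\chi(x)=\Gamma(x)\vartheta(x/\ell)$, where $\vartheta$ is a smooth cutoff which equals $1$ near $0$ and is supported in $(-\frac13,\frac13)^d$. The standard estimates for $\Gamma$ and its gradient \cite{LL} give $\sum|\chi|\le C\ell^2$. They also show that the lattice Laplacian of $\chi$ is $\omega-\delta_0$, where $\sum\omega=1$ and $|\omega|\le C\ell^{-d}$.

Fix $s\in\Sigma$, and let $\bar w^N(s)$ be the average of $w^N$ over the cell of side $\ell$ centered at $s$. Test \eqref{eq:heat} against the translate of $\chi$ centered at $s$. As long as $e^N(s)>0$ we have $w^N(s)=\vp_c$, and therefore
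\[
\ell^{-d}e^N_t(s)=\theta_0(s)-\alpha\int_0^t[\vp_c-\bar w^N_\tau(s)]\,d\tau+\mathrm{err}_t(s).
\]
By the Poincar\'e inequality in each cell, the average over $s$ of $\sup_{t\le T}|\mathrm{err}_t(s)|$ is at most $o(1)+C\ell/N$, which tends to $0$.

The integrand above is nonnegative, and $e^N(s)$ stays at $0$ once it gets there. So the formula holds for all $t$ if we take the positive part of its main term. The functions $\int_0^tw^N$ have bounded energy, so they converge strongly. This gives \eqref{eq:evap}.

For uniqueness, take two solutions and let $U_t=\int_0^t[\Phi(u)-\Phi(u')]$. Then $(u-u')+(\theta-\theta')=\Delta U$ and $|\theta-\theta'|\le\alpha|U|$. Multiply by $\partial_tU$ and integrate to obtain
\[
\frac1{\|g\|_\infty}\int_0^t\|\partial_\tau U\|_2^2\,d\tau\le\alpha\int_0^t\|U\|_2\|\partial_\tau U\|_2\,d\tau\le\alpha t\int_0^t\|\partial_\tau U\|_2^2\,d\tau.
\]
So $U=0$ for small $t$, and then for all $t$ by iteration. Hence $\theta=\theta'$ and $u=u'$.
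\end{proof}

\section{Open questions}\label{sec:open}

\textbf{Other jump rates.} Theorems \ref{thm:main} and \ref{thm:unbounded} leave out rates with $\vp_c<\infty$ which do not converge. Theorem \ref{thm:ergodic} holds for them, but the emission rate of a condensate may then depend on its surroundings. We also do not know whether superlinear rates can be treated without the gap condition (b).

\textbf{Speed of convergence.} Lemmas \ref{lem:GNZ} and \ref{lem:chain} are quantitative, while Proposition \ref{prop:local} uses compactness. For $g(k)=1+b/k$ we expect the error in \eqref{eq:main} to be bounded by a power of $\bk$.

\textbf{Large deviations.} Theorem \ref{thm:ergodic} is at the exponential scale needed for a dynamical large deviation principle. Proposition \ref{prop:evap} suggests that for condensing rates in $d\ge3$, the rate function should involve the capacity of the condensates as well as their mass.

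\end{document}
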